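# Euler products and rational points on complete intersections over function fields of arbitrary dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count rational points of large height on complete intersections over the function field of a smooth projective variety of any dimension over a finite field. The main term is an Euler product over the closed points of the base, as in the conjecture of Manin and Peyre. The formula holds for general equations over every finite field, including $\mathbf F_2$. The number of variables required is polynomial in the degree and independent of the height of the coefficients. Exponential sums are bounded by Frobenius splitting numbers, which we estimate by degeneration and induction on the dimension of the base.

## 1. Introduction

Let $k$ be a finite field of characteristic $p$ with $q$ elements. Let $B\subset\mathbf P^M_k$ be a smooth, projective, geometrically integral variety of dimension $m\ge1$, and let $K$ be its function field.

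If $B$ is a curve, the conjecture of Manin and Peyre [Pey] predicts the number of $K$-points of large height on a Fano variety, with an Euler product as leading constant. Bourqui [Bou, §4.3] states this prediction together with geometric and motivic counterparts, which he studies for toric varieties. For complete intersections the main tool is Birch's circle method [Bir]. Over $\mathbf F_q(t)$, for forms of degree $d<p$, it was carried out by Lee [Lee] with exponentially many variables. Hase-Liu [HL] treats smooth hypersurfaces with quadratically many variables, provided that $p>d$ and $q$ is large compared with $d$.

If $\dim B\geq 2$, much less is known. Browning and Yamagishi [BY] and Mishra [Mis] use the circle method to study morphisms from a projective space to a fixed hypersurface. Here we treat an arbitrary base $B$, non-constant equations and every finite field.

Put $V_j=H^0(B,\mathcal O(j))$. Let $F=(F_1,\dots,F_R)$ be a system of forms of degree $d\ge2$ in $n$ variables, with coefficients in $V_a$ for some $a\geq0$. It defines a subscheme $\mathcal X\subset B\times\mathbf P^{n-1}$ with generic fibre $X$. We write $F_x$ for the specialisation of $F$ at a point $x$ of $B$.

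A point of $X(K)$ has *height* $\mathcal O(e)$ if it has coordinates $y\in V_e^n$ whose common zero locus has codimension at least $2$. Let $N(e)$ be the number of these points. Let $N^*(e)$ count those for which the locus is empty, that is, the regular sections of $\mathcal X\to B$. The two numbers agree if $m=1$. Put
$$\Delta(e)=n\dim V_e-R\dim V_{de+a}.$$
For a closed point $x\in B$, put
$$\omega_x=\lim_{\ell\to\infty}\frac{\#\{y\in(\mathcal O_x/\mathfrak m_x^\ell)^n:\ F(y)=0\}}{\#(\mathcal O_x/\mathfrak m_x^\ell)^{\,n-R}},$$
and define $\omega_x^*$ by adding the condition $y\not\equiv0\bmod\mathfrak m_x$.

**Theorem 1.1.** *There is a constant $C$, depending only on $B\subset \mathbf P^M_k$, such that in each of the two cases below the limits $\omega_x,\omega_x^*$ exist, their products converge absolutely, and, as $e\to\infty$,*
$$N^*(e)=\frac{q^{\Delta(e)}}{q-1}\Big(\prod_x\omega_x^*+o(1)\Big),\qquad N(e)=\frac{q^{\Delta(e)}}{q-1}\Big(\prod_x\omega_x+o(1)\Big)\ \text{ if }m\ge2.$$

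1. *The field $k$ is arbitrary, $n\ge CR^3d^{2m+2}$, and $F_x\notin\mathcal Y$ with finitely many exceptions $x$. Here $\mathcal Y$ is a certain closed cone of codimension $m+1$ in the space of systems with constant coefficients. It is defined over $\mathbf F_p$ and does not depend on $a$. As $a\to\infty$, this condition holds for a proportion $1-O(a^{m-1}q^{-a})$ of all $F$.*

2. *We have $p>d$ and $q\ge d^4$, and $F_x$ has Birch rank at least $CR^2d^{2m}$ with finitely many exceptions $x$.*

*In both cases $\omega_x\geq\omega_x^*>0$ at every non-exceptional point.*

By the Birch rank we mean the least codimension of the affine singular locus of a non-trivial $\bar k$-linear combination of the forms. If $\mathcal X_x$ is a smooth complete intersection over the residue field $k_x$, of cardinality $q_x$, Hensel's lemma gives
$$\omega_x^*=(1-q_x^{-1})\,\frac{\#\mathcal X_x(k_x)}{q_x^{\dim\mathcal X_x}}.$$
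This is Peyre's local factor for Picard rank one. Since $\Delta(e)$ tends to $-\infty$ when $n<Rd^m$, the exponent of $d$ has to grow at least linearly with $m$.

We also obtain the geometric counterpart. In case 1, its hypothesis holds on a dense open subset of the space of all $F$, for each $a$.

**Corollary 1.2.** *In either case, suppose that there is no exceptional point. For all large $e$, the space of regular sections of height $\mathcal O(e)$ is geometrically irreducible of dimension $\Delta(e)-1$ and has a $k$-point.*

To our knowledge, no asymptotic formula of this kind was available for non-constant complete intersections over a base of dimension at least two. The theorem has two limitations. Over small fields it treats general equations, not all smooth ones. It also excludes families that degenerate badly along a subvariety of positive dimension.

The proof has three ingredients.

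1. **A bound for exponential sums by the rank of a multiplication operator.** This method goes back to Smolensky [Smo]. Its use for exponentially small bounds is due to Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola [CHLLTV], and for $p=2$ our invariant is the rank defect of [Cor].

2. **The rank of a linear form on $V_N$**, which replaces the denominator in Dirichlet approximation. A rank of this kind is used on $\mathbf P^1$ in [HL].

3. **A degeneration that splits an exponential sum on $B$ into many independent sums on a hyperplane section.** It uses convex weights, as in Viro's patchworking and in [HL]. We apply it to whole cones of linear forms. The main point is Proposition 4.5, whose second part has no additive error. This permits the induction on $m$ and makes $C$ independent of $a$.

Sections 2, 3 and 4 develop these ingredients in turn. Section 5 contains the proofs of the theorem and the corollary.

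## 2. Exponential sums and Frobenius splitting

### 2.1. Some definitions

Unless stated otherwise, forms have degree $d$ and are defined on finite-dimensional $\bar k$-vector spaces. We write $P\oplus Q$ for a sum in disjoint variables. On each finite field of characteristic $p$, let $\psi(t)=\exp(2\pi i\operatorname{Tr}(t)/p)$. The symbol $\mathbf E$ denotes an average.

**Definition 2.1.** A *gauge* assigns to each form $P$ an element $\sigma(P)\in[0,\infty]$, subject to four conditions.

- **(G1)** $\sigma(P\circ g)\le\sigma(P)$ for every linear map $g$.
- **(G2)** $\sigma(P\oplus Q)\ge\sigma(P)+\sigma(Q)$.
- **(G3)** On the forms on a given space, $\sigma$ takes finitely many values, and the sets $\{\sigma\le t\}$ are Zariski closed.
- **(G4)** If $P$ is a polynomial of degree at most $d$ in $\nu$ variables over a finite extension $k'$ of $k$, with part $P_d$ of degree $d$, then
$$\big|\mathbf E_{y\in k'^{\nu}}\psi(P(y))\big|\le2\,(\#k')^{-\sigma(P_d)}.$$

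By (G1), a gauge is unchanged when $P$ is multiplied by a non-zero scalar or pulled back by a linear surjection.

### 2.2. A first gauge: the singular locus

Suppose that $p>d$ and $q\ge d^4$. Then $\sigma(P)=\frac14\operatorname{codim}\operatorname{Sing}(P)$ is a gauge, where $\operatorname{Sing}(P)$ is the cone on which all first derivatives vanish. Conditions (G1) to (G3) are elementary.

Condition (G4) follows from [HL, Theorem 7], which rests on work of Katz and of Wan and Zhang. That theorem states that, if $P$ has degree $d$ prime to $p$, $q>(d-1)^2$ and $c=\operatorname{codim}\operatorname{Sing}(P_d)$, then
$$|\mathbf E\,\psi(P)|\le\frac{\big((d-1)/\sqrt q\big)^{c}}{1-(d-1)/\sqrt q}.$$

### 2.3. A second gauge: Frobenius splitting

Now let $k$ be arbitrary. A form $P$ in $\nu$ variables acts by multiplication on
$$\mathcal T=\bar k[y_1,\dots,y_\nu]/(y_1^p,\dots,y_\nu^p),$$
an algebra that does not depend on the choice of linear coordinates. We have $P^p=0$. Put
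$$h(P)=1-p^{1-\nu}\operatorname{rk}(P^{p-1}:\mathcal T\to\mathcal T).$$
This is the proportion of $\mathcal T$ occupied by Jordan blocks of size less than $p$. The rank in the formula is the first Frobenius splitting number of the cone $P=0$.

**Proposition 2.2.** *The function $\sigma=-\log_p h$ is a gauge.*

*Proof.* Condition (G3) is the semicontinuity of rank. Adding unused variables does not change $h$. So in (G1) we may assume that $g$ is an endomorphism. It is then a limit of automorphisms, and (G3) applies.

For (G2), let $v$ generate a Jordan block $J$ of size $p$ for $P$, and let $J'$ be any block for $Q$. The map $w\mapsto(P+Q)^{p-1}(v\otimes w)$ is injective on $J'$, because one of its components is $P^{p-1}v\otimes w$. Hence $J\otimes J'$ is a sum of blocks of size $p$. By symmetry, $h(P\oplus Q)\le h(P)h(Q)$.

For (G4), first work over $\mathbf F_p$. The algebra of functions on $\mathbf F_p^\nu$, filtered by degree, has associated graded algebra $\mathbf F_p[y]/(y_1^p,\dots,y_\nu^p)$. For $c\in\mathbf F_p$, multiplication by $1-(P-c)^{p-1}$ has rank $\#\{P=c\}$. Its associated graded operator of degree $d(p-1)$ is $-P_d^{p-1}$. Therefore
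$$\#\{P=c\}\ge p^{\nu-1}(1-h(P_d))\qquad\text{for every }c.$$
The excesses in these $p$ inequalities add up to $p^\nu h(P_d)$, so $|\mathbf E\,\psi(P)|\le h(P_d)$.

Over $\mathbf F_{p^f}$, apply this to $\operatorname{Tr}\circ P$, a polynomial over $\mathbf F_p$ in $f\nu$ variables. Over $\bar k$, its part of degree $d$ is the direct sum of the $f$ conjugates of $P_d$. We obtain the bound $h(P_d)^f$. ∎

**Lemma 2.3.** *There is an absolute constant $C_0\in\mathbf N$ with the following property. Take $g$ groups of $\ell=C_0d^2$ variables, and $\mu\in\mathbf N^g$ with sum $d$. A general form $P$ of multidegree $\mu$ satisfies $h(P)\le1-4^{-g}$.*

*Proof.* Let $\mathcal S$ be the space of forms of multidegree $\mu$. There are finitely many nilpotent conjugacy classes in $\operatorname{End}(\mathcal T)$, so a dense open subset of $\mathcal S$ maps into one of them. Let $P$ belong to this subset. The tangent space of its class is $[P,\operatorname{End}(\mathcal T)]$, because centralisers in $\mathrm{GL}(\mathcal T)$ are smooth. Thus every $Q\in\mathcal S$ acts as a commutator $[P,H]$.

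We use the identity behind the Kleinecke–Shirokov theorem. Let $\delta=[P,\cdot]$, and write $Q_i=\delta H_i$ for $Q_1,\dots,Q_{p-1}\in\mathcal S$. Since $\delta^2H_i=0$, Leibniz's rule gives
$$\delta^{p-1}(H_1\cdots H_{p-1})=(p-1)!\,Q_1\cdots Q_{p-1}.$$
On $\ker P$, the operator $\delta^{p-1}(H)$ equals $P^{p-1}H$. Hence every monomial of multidegree $(p-1)\mu$ maps $\ker P$ into $\operatorname{im}P^{p-1}$.

Let $\mathcal T(s)$ be spanned by the monomials of degree at most $(\ell-s)(p-1)/2$ in each group. The divisors of a monomial can be partitioned into symmetric chains [BTK]. Moving up these chains in each group gives an injection $w\mapsto w'$ from the monomials of $\mathcal T(d)$ to the non-zero monomials of $\mathcal T$, such that $w'/w$ is a monomial of multidegree $(p-1)\mu$.

Fix a monomial order. If $v\in\ker P\cap\mathcal T(d)$ has leading monomial $w$, then $(w'/w)v\in\operatorname{im}P^{p-1}$ has leading monomial $w'$. So
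$$\operatorname{rk}P^{p-1}\ge\dim(\ker P\cap\mathcal T(d))\ge\tfrac1p\dim\mathcal T(3d).$$
The second inequality holds because the $\bar k[P]$-module generated by $\mathcal T(3d)$ lies in $\mathcal T(d)$ and is killed by $P^p$.

It follows that $1-h(P)\ge\pi^g$, where $\pi$ is the probability that a sum of $\ell$ independent uniform variables on $\{0,\dots,p-1\}$ lies at least $3d(p-1)/2$ below its mean. The Berry–Esseen theorem gives $\pi=\frac12+O(d/\sqrt\ell)$ uniformly in $p$. Choose $C_0$ so that $\pi\geq\frac14$. ∎

### 2.4. Polarisation

Let $\sigma$ be a gauge and $\Phi:\bar k^n\to\bar k^R$ a system of forms. Let $\Phi^{[1]}$ be the system of $R(d+1)$ forms given by the coefficients in $\tau$ of $\Phi(y+\tau y')$. Iterating, we obtain $\Phi^{[m]}$, the system of coefficients of
$$\Phi\Big(\sum_{\epsilon\in\{0,1\}^m}\tau^\epsilon y_\epsilon\Big).$$
Put $\Phi^{[0]}=\Phi$ and
$$\kappa_m(\Phi)=\min_{\beta\ne0}\sigma(\beta\circ\Phi^{[m]}),$$
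where $\beta$ runs over the linear forms on the target.

We have $\kappa_{m-1}(\Phi^{[1]})=\kappa_m(\Phi)$. Restriction to a subspace cannot increase $\kappa_m$. The condition $\kappa_m(\Phi)\ge\kappa$ is open, by (G3) and the properness of projective space.

For a form $G$, let $G_\mu$ be the component of multidegree $\mu$ of $G(\sum_\epsilon y_\epsilon)$.

**Proposition 2.4.**

1. *For the gauge of §2.2, $\kappa_m(\Phi)$ is at least a quarter of the Birch rank of $\Phi$.*
2. *For the gauge of §2.3 and $\kappa\geq1$, there is $n_0=O_m(R\kappa d^2\log p)$ such that a general system in $n_0$ variables has $\kappa_m\ge\kappa$.*

*Proof.* Write $\beta=(\beta_J)$ with $J\in\{0,\dots,d\}^m$ and $\beta_J\in\bar k^R$. Then
$$\beta\circ\Phi^{[m]}=\sum_\mu(\beta_{J(\mu)}\cdot\Phi)_\mu,\qquad J(\mu)=\sum_\epsilon\mu_\epsilon\,\epsilon,$$
and every $J$ is of the form $J(\mu)$. Choose a vertex $\mu$ of the convex hull of $\{\mu:\beta_{J(\mu)}\ne0\}$. Rescaling the $y_\epsilon$ and passing to the limit isolates the corresponding term. By (G1) and (G3),
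$$\kappa_m(\Phi)\ge\min_{\xi\ne0,\ \mu}\sigma\big((\xi\cdot\Phi)_\mu\big).$$
If $p>d$, then $G_\mu(y,\dots,y)$ is a non-zero multiple of $G(y)$. This proves part 1.

For part 2, put $g=2^m$ and $\ell=C_0d^2$. For each $\mu$, the condition $h(G_\mu)\le1-4^{-g}$ on a form $G$ in $g\ell$ variables is open. It is non-empty by Lemma 2.3: if $G$ has multidegree $\mu$, restricting each $y_\epsilon$ to its own group of variables turns $G_\mu$ into $G$. So some $G$ satisfies all these conditions.

Let each of the $R$ components of $\Phi$ be a direct sum of $t$ copies of $G$, all $Rt$ copies having disjoint variables. By (G2), $\kappa_m(\Phi)\ge t\,4^{-g}/\log p$. Take $t=\lceil4^g\kappa\log p\rceil$ and use openness. ∎

## 3. The rank of a linear form

Let $S$ be the polynomial ring in $x_0,\dots,x_M$ over a field. For a linear form $\alpha$ on $S_N$, let $\operatorname{Ann}(\alpha)$ be the homogeneous ideal whose part of degree $j\le N$ is $\{f:\alpha(fS_{N-j})=0\}$, and which contains $S_j$ for $j>N$. The Hilbert function $\chi$ of $S/\operatorname{Ann}(\alpha)$ satisfies $\chi(j)=\chi(N-j)$. The *rank* of $\alpha$ is
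$$\rho(\alpha)=\chi(\lfloor N/2\rfloor).$$
It vanishes only for $\alpha=0$.

Fix a monomial order. Call a monomial *standard* if it is not in the initial ideal of $\operatorname{Ann}(\alpha)$. There are $\chi(j)$ standard monomials of degree $j$, and divisors of standard monomials are standard.

### 3.1. The Hilbert function

The first part of the next lemma is familiar from the theory of cactus varieties [BB].

**Lemma 3.1.**

1. *If $r=\rho(\alpha)$ and $N\ge2r+2$, then $\alpha$ factors through restriction to a subscheme $\Gamma\subset\mathbf P^M$ of length $r$. Moreover $\operatorname{Ann}(\alpha)_j=(I_\Gamma)_j$ for $r\le j\le N-r$.*
2. *If $N$ is even, then $\chi(j)\le2^M\rho(\alpha)$ for all $j$.*

*Proof.* 1. We may assume $r\geq1$. By Macaulay's theorem [BH, 4.2.10], $\chi(j)\le j$ implies $\chi(j+1)\le\chi(j)$. So $\chi\le r$ from degree $\lfloor N/2\rfloor$ on, and hence everywhere by symmetry. It follows that $\chi$ is non-increasing from degree $r$ on. By symmetry again, $\chi=r$ on $[r,N-r]$.

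By Gotzmann's persistence theorem [BH, 4.3.3], the ideal generated by $\operatorname{Ann}(\alpha)_r$ has codimension $r$ in every degree $j\ge r$. It defines a scheme $\Gamma$ of length $r$. It agrees with $I_\Gamma$ in those degrees, since $\Gamma$ imposes $r$ independent conditions there. Both claims follow.

2\. Give the pair of standard monomials $(w/x_i,w)$ a weight equal to the exponent of $x_i$ in $w$. Double counting gives $(j+1)\chi(j+1)\le(j+M+1)\chi(j)$. So $\chi(j)/\binom{j+M}M$ is non-increasing. This proves the claim for $N/2\le j\le N$, and symmetry gives the rest. ∎

If $\alpha$ vanishes on $I_B$ and $I_B$ is generated in degrees at most $N/2$, the scheme $\Gamma$ lies in $B$.

### 3.2. Counting linear forms

**Proposition 3.2.** *Put $\gamma_0=1$ and $\gamma_M=4\gamma_{M-1}+6$. Over $\mathbf F_q$, for all $N,r\ge0$, at most $q^{\gamma_Mr}$ linear forms on $S_N$ have rank at most $r$.*

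*Proof.* The argument is modelled on Feng–Rao decoding [FR]. We use induction on $M$. The cases $M=0$ and $r=0$ are clear.

Suppose first that $N\le2r+1$. Set $x_0=1$, and let $\mathcal P_b$ be the space of polynomials of degree at most $b$. Let $\rho_b$ be the rank of the pairing $\alpha(fg)$ on $\mathcal P_{\lfloor b/2\rfloor}\times\mathcal P_{\lceil b/2\rceil}$, with $\rho_{-2}=\rho_{-1}=0$. The sequence $\rho_0\le\dots\le\rho_N\le r$ can be chosen in at most $2^{N+r+1}\le q^{5r}$ ways. Fix it.

Let $\alpha,\alpha'$ have this sequence and agree on $\mathcal P_{b-1}$. Split the rows and columns of their matrices at stage $b$ according to whether they have top degree. The two matrices differ only in the block where both have top degree. The opposite block has rank $\rho_{b-2}$. Take Schur complements with respect to a maximal invertible submatrix of that opposite block. Each has rank $\rho_b-\rho_{b-2}$.

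Hence the form induced by $\alpha-\alpha'$ on $\mathcal P_b/\mathcal P_{b-1}$ has rank at most $2(\rho_b-\rho_{b-2})$. These bounds add up to at most $4r$. The quotient $\mathcal P_b/\mathcal P_{b-1}$ is a space of homogeneous polynomials in $M$ variables, so the induction hypothesis applies at each stage. There are thus at most $q^{(5+4\gamma_{M-1})r}$ choices of $\alpha$.

Now suppose that $N\ge2r+2$. Take $\Gamma$ from Lemma 3.1 and trivialise $\mathcal O_\Gamma(1)$. Then $\alpha$ comes from a linear form on $\mathcal O_\Gamma$ whose multiplication pairing is non-degenerate. The same linear form defines $\alpha'$ on $S_{2r}$, of rank at most $r$, with $\operatorname{Ann}(\alpha')_r=(I_\Gamma)_r$. This space determines $\Gamma$. So the first case bounds the number of possible $\Gamma$, and each carries at most $q^r$ linear forms. ∎

We write $\gamma=\gamma_M$ from now on. For $M\geq1$ we have $\gamma\ge10$ and $\gamma>M$.

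### 3.3. Powers outside the annihilator

Put
$$A=\max_{j<(M+1)d}\dim(S/I_B)_j.$$
Then $A=O_B(d^m)$.

**Lemma 3.3.** *Let $\alpha$ be a linear form on $S_N$ vanishing on $I_B$. Suppose that $e'=\lfloor N/2d\rfloor-M\geq0$. There is a subspace $U\subset S_{e'}$ of dimension at least $\rho(\alpha)/A$ such that $u^d\notin\operatorname{Ann}(\alpha)$ for every non-zero $u\in U$.*

*Proof.* Let $U$ be spanned by the monomials of degree $e'$ whose $d$-th power is standard. For $0\neq u\in U$, the leading monomial of $u^d$ is standard, so $u^d\notin\operatorname{Ann}(\alpha)$.

Every standard monomial of degree $\lfloor N/2\rfloor$ can be written $u^dv$, with $u$ a monomial of degree $e'$. Then $u\in U$, and $v$ is standard of a fixed degree less than $(M+1)d$. There are at most $A$ choices for $v$. ∎

## 4. Cones of linear forms

In this section we work over $\bar k$ and fix a gauge $\sigma$. All cones are closed and irreducible. If $\Phi:W\to E$ is a homogeneous polynomial map of degree $d$ and $Z\subset E^*$ is a cone, put
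$$\sigma(Z)=\max_{\beta\in Z}\sigma(\beta\circ\Phi).$$
By (G3), the maximum is attained on a dense open subset of $Z$. Our aim is to bound $\sigma(Z)$ below by a multiple of $\dim Z$.

### 4.1. A splitting lemma

Suppose that $W=W^0\supset W^1\supset\cdots$ and $E=E^0\supset E^1\supset\cdots$ are filtered. Suppose also that, whenever $y_s\in W^{i_s}$, the coefficient of $t^\mu$ in $\Phi(\sum t_sy_s)$ lies in $E^{\sum\mu_si_s}$. The coefficients of $\Phi(y+\tau y')$ then induce maps
$$\Phi_i:\operatorname{gr}^iW\oplus\operatorname{gr}^{i+1}W\longrightarrow\bigoplus_{j=0}^d\operatorname{gr}^{di+j}E.$$

**Lemma 4.1.** *Let $L\geq1$ and let $Z\subset(E/E^{dL})^*$ be a cone. There are a set $I\subset\{0,\dots,L-1\}$ and cones $Z_i$ of linear forms on the targets of the $\Phi_i$ such that*
$$\sum_{i\in I}\dim Z_i\ge\tfrac13\dim Z,\qquad\sigma(Z)\ge\sum_{i\in I}\sigma(Z_i).$$

*Proof.* Split both filtrations, and restrict $\Phi$ to the variables $y_i\in\operatorname{gr}^iW$ with $0\le i\le L$. Put $w(i)=(L-i)^2$ and
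$$\nu(di+j)=(d-j)\,w(i)+j\,w(i+1)\qquad(0\le i<L,\ 0\le j\le d).$$
The function $w$ is strictly convex and $\nu$ is strictly decreasing.

Let $b=di+j<dL$. A term in the variables $y_{i_1},\dots,y_{i_d}$ occurs in the $b$-th component of $\Phi$ only if $\sum i_s\le b$. For such a term,
$$\sum_s w(i_s)\ge\nu\Big(\sum_s i_s\Big)\ge\nu(b).$$
Equality holds throughout exactly when $\sum i_s=b$ and all $i_s\in\{i,i+1\}$.

Define $\Phi^t$ by substituting $t^{w(i)}y_i$ for $y_i$ and dividing the $b$-th component by $t^{\nu(b)}$. It is polynomial in $t$. At $t=0$, its component of index $di+j$ is the $j$-th component of $\Phi_i$.

Consider the closure of the set of pairs $\big(t,(t^{\nu(b)}\beta_b)_b\big)$ with $t\ne0$ and $\beta\in Z$. Its fibre at $t=0$ contains the origin, is stable under scaling, and has pure dimension $\dim Z$. Let $Z'$ be an irreducible component of this fibre. By (G1) and (G3),
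$$\sigma(\beta'\circ\Phi^0)\le\sigma(Z)\qquad(\beta'\in Z').$$

Let $Z_i$ be the closure of the projection of $Z'$ to the coordinates $di\le b\le di+d$, with the convention $\beta'_{dL}=0$. Then $\sum_i\dim Z_i\ge\dim Z$. Let $I$ be a residue class modulo $3$ carrying at least a third of this sum.

Set all variables equal to zero except $y_i$ and $y_{i+1}$ for $i\in I$. The form $\beta'\circ\Phi^0$ becomes the direct sum, over $i\in I$, of the projections of $\beta'$ composed with $\Phi_i$. Take $\beta'$ general and apply (G1) and (G2). ∎

### 4.2. The local case

**Lemma 4.2.** *Let $F$ be a system of $R$ forms over $\mathcal O=\bar k[[t_1,\dots,t_m]]$ whose reduction satisfies $\kappa_m\ge\kappa$. Let $\Phi$ be the map induced by $F$ over a quotient of $\mathcal O$ of finite length. Then every cone $Z$ of linear forms on its target satisfies*
$$\sigma(Z)\ge\frac{\kappa\dim Z}{R\,(3d+3)^m}.$$

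*Proof.* If $m=0$, then $\dim Z\le R$, and every non-zero element of $Z$ gives a form with $\sigma\ge\kappa$.

Let $m\ge1$. Enlarging the quotient does not change $\sigma(Z)$. So we may take the quotient to be $\mathcal O/(t_1^L,\dots,t_{m-1}^L,t_m^{dL+1})$, with $Z$ vanishing on multiples of $t_m^L$. Filter by powers of $t_m$. Each $\Phi_i$ is induced by $(F|_{t_m=0})^{[1]}$. This system has $R(d+1)$ components, and its reduction has $\kappa_{m-1}\ge\kappa$. Apply Lemma 4.1 and induction. ∎

### 4.3. The projective case

For the induction, let $B\subset\mathbf P^M_{\bar k}$ be smooth and projective of pure dimension $m\geq0$, possibly disconnected. Let
$$F:\mathcal E=\bigoplus_i\mathcal O(b_i)\longrightarrow\mathcal M=\bigoplus_{j=1}^R\mathcal O(a_j)$$
be a homogeneous polynomial map of degree $d$. It induces maps
$$F_{(e)}:W_e=H^0(\mathcal E(e))\longrightarrow E_e=H^0(\mathcal M(de)).$$
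We take $e$ so large that all these sections come from $S$. An element $\alpha\in E_e^*$ is an $R$-tuple of linear forms. Let $\rho(\alpha)$ be the largest of the ranks of their pull-backs to $S$. For a homogeneous ideal $J\subset S$, let $W_{e,J}\subset W_e$ be the image of $\bigoplus_iJ_{e+b_i}$.

**Lemma 4.3.** *Let $e$ be large in terms of $B$ and $F$. Let $\alpha\in E_e^*$, and suppose that $\dim(S/J)_j\le c$ for all $j$. There are an integer $e''\ge e/3$ and a cone $Z\subset E_{e''}^*$, consisting of linear forms $\alpha(u^d\,\cdot)$, such that*
$$\dim Z\ge\rho(\alpha)/A-c,\qquad\sigma\big(\alpha\circ F_{(e)}|_{W_{e,J}}\big)\ge\sigma(Z).$$

*Proof.* Apply Lemma 3.3 to a component of $\alpha$ of largest rank. It gives $U\subset S_{e'}$ with $e'=e/2+O(1)$. Put $e''=e-e'$. The map
$$U\cap J\longrightarrow E_{e''}^*,\qquad u\longmapsto\alpha(u^d\,\cdot)$$
is homogeneous and vanishes only at $0$. It is therefore finite, and its image $Z$ is a cone of dimension $\dim(U\cap J)$. For $y\in W_{e''}$ we have $uy\in W_{e,J}$ and $\alpha(F(uy))=\alpha(u^dF(y))$. Apply (G1). ∎

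Fix $\kappa>0$ and put
$$\lambda=\frac{\kappa}{R\,(6d+6)^m}.$$
Call $x\in B$ *good* if $\kappa_m(F_x)\ge\kappa$. Write $x^\ell$ for the subscheme of $B$ defined by $\mathfrak m_x^\ell$. For a finite subscheme $\Gamma\subset B$, let $\Lambda_\Gamma\subset E_e^*$ be the space of linear forms that factor through restriction to $\Gamma$.

**Lemma 4.4.** *Let $\Gamma=x_1^\ell\cup\dots\cup x_s^\ell$, where the $x_i$ are distinct good points. Let $e$ be large in terms of $B$, $F$, $s$ and $\ell$. Let $Z\subset\Lambda_\Gamma=\bigoplus_i\Lambda_{x_i^\ell}$ be a cone, and let $Z_i$ be the closures of its projections. Then*
$$\sigma(Z)\ge2^m\lambda\sum_i\dim Z_i\geq\lambda\dim Z.$$

*Proof.* The restriction maps from $W_e$ and $E_e$ to $\Gamma$ are surjective. So $\beta\circ F_{(e)}$ is the pull-back, by a surjection, of the direct sum of the corresponding local forms. Take $\beta\in Z$ general, and apply (G2) and Lemma 4.2. ∎

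**Proposition 4.5.**

1. *Suppose that $m\ge1$ and that all but finitely many points are good. There is an integer $z_0$ such that, for all large $e$, every cone $Z\subset E_e^*$ of dimension at least $z_0$ satisfies $\sigma(Z)\ge\lambda\dim Z$.*
2. *Suppose that $m\geq 0$ and that all points are good. Then the same conclusion holds with $z_0=0$.*

*Proof.* For $m=0$, part 2 is Lemma 4.4. We prove the two parts alternately by induction.

*Part 2 in dimension $m-1$ implies part 1 in dimension $m$.* Choose a linear form $t$ cutting out a smooth hyperplane section $B'$ that contains only good points. On $B'$, consider
$$F'=F^{[1]}:\mathcal E\oplus\mathcal E(-1)\longrightarrow\bigoplus_{j=0}^d\mathcal M(-j).$$
It has $R(d+1)$ components and satisfies $\kappa_{m-1}\ge\kappa$ everywhere. Part 2 applies to it, with constant $6\lambda$.

Filter $W_e$ and $E_e$ by divisibility by powers of $t$. By Serre vanishing, the map $\Phi_i$ of §4.1 is $F'_{(e-i)}$ as soon as $e-i\ge e_1$, for some $e_1$ independent of $e$. Enlarge $e_1$ so that part 2 holds for $F'$ in those degrees.

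Put $L=e-e_1$. The subspace of index $dL$ in the filtration of $E_e$ is $t^{dL}E_{e_1}$. Its dimension does not depend on $e$. Put $z_0=2\dim E_{e_1}$. If $\dim Z\ge z_0$, the intersection of $Z$ with the annihilator of this subspace contains a cone of dimension at least $\frac12\dim Z$. Lemma 4.1 gives
$$\sigma(Z)\ge6\lambda\cdot\tfrac13\cdot\tfrac12\dim Z.$$

Together with Lemma 4.3, this shows that for large $e$, and all $\alpha$, $J$, $c$ as in that lemma,
$$\sigma\big(\alpha\circ F_{(e)}|_{W_{e,J}}\big)\ge\lambda\big(\rho(\alpha)/A-c-z_0\big).\tag{4.1}$$

*Part 1 implies part 2 in the same dimension.* Let $\dim Z<z_0$, and put $\ell=2Az_0$. If $Z$ contains an element of rank at least $\ell$, then (4.1) with $J=S$ gives $\sigma(Z)\ge\lambda z_0$, which suffices.

Otherwise, by Lemma 3.1, each element of $Z$ lies in some $\Lambda_\Gamma$ with $\Gamma=x_1^\ell\cup\dots\cup x_s^\ell$ and $s\le R\ell$. For large $e$ and fixed $s$, these spaces form a vector bundle over the configuration space of $s$ points, which has dimension $ms$.

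Choose $s$ minimal such that they cover a dense subset of $Z$. Let $Z^\circ\subset Z$ be a dense open subset that meets none of the spaces attached to fewer points. By the theorem on fibre dimensions, there are $x_1,\dots,x_s$ and a component $Z'$ of $Z\cap\Lambda_\Gamma$ that meets $Z^\circ$ and has dimension at least $\dim Z-ms$.

Since $Z'$ meets $Z^\circ$, all its projections $Z'_i$ are non-zero. Thus
$$\sum_i\dim Z_i'\ge\max(s,\ \dim Z-ms)\ge\frac{\dim Z}{m+1}.$$
As $2^m\ge m+1$, Lemma 4.4 gives $\sigma(Z)\ge\sigma(Z')\ge\lambda\dim Z$. ∎

## 5. Proof of the announced results

We return to the notation of the introduction. Thus $W_e=V_e^n$ and $E_e=V_{de+a}^R$. Linear forms, ideals and subschemes are now defined over $k$.

**Theorem 5.1.** *Let $\sigma$ be a gauge, and put $\kappa=2\gamma AR^2(6d+6)^m$. Suppose that $n\ge2^M\gamma AR+2\gamma$, and that $\kappa_m(F_x)\ge\kappa$ at all geometric points outside a finite set of exceptional closed points. Then the conclusions of Theorem 1.1 hold. If there is no exceptional point, so does the conclusion of Corollary 1.2.*

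We prove this in §§5.1 to 5.3. Note that $\lambda=2\gamma AR$.

### 5.1. The sum over linear forms

Let $J$ be a homogeneous ideal with $\dim(S/J)_j\le c$ for all $j$. Let $Y\subset W_e$ be a coset of $W_{e,J}$, and put
$$T_Y(\alpha)=\mathbf E_{y\in Y}\,\psi(\alpha(F(y))),\qquad r_0=A(c+z_0).$$
The part of degree $d$ of the phase is $\alpha\circ F_{(e)}|_{W_{e,J}}$. By (G4) and (4.1),
$$|T_Y(\alpha)|\le2q^{-2\gamma R(\rho(\alpha)-r_0)}.$$
By Proposition 3.2, at most $q^{\gamma Rr}$ elements of $E_e^*$ have rank at most $r$. Therefore
$$\sum_{\rho(\alpha)>r}|T_Y(\alpha)|\le4q^{\gamma R(2r_0-r-1)}\quad(r\ge r_0),\qquad\sum_\alpha|T_Y(\alpha)|\le2q^{\gamma Rr_0}.\tag{5.1}$$
These bounds hold for $e\ge e_0$, where $e_0$ does not depend on $J$ or $Y$.

For a subset $Y\subset W_e$, put
$$\mu_e(Y)=q^{-\Delta(e)}\,\#\{y\in Y:F(y)=0\}.$$
Orthogonality of characters gives
$$\mu_e(Y)=\sum_{\alpha\in E_e^*}\mathbf E_{y\in W_e}\,\mathbf 1_Y(y)\,\psi(\alpha(F(y))).\tag{5.2}$$

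### 5.2. The Euler product

Fix a finite subscheme $\Gamma_0\subset B$ and a subset $\mathcal C\subset\mathcal O_{\Gamma_0}^n$ stable under multiplication by units. Let $Y_{\mathcal C}\subset W_e$ be its preimage. It is a union of cosets of $W_{e,J}$ for $J=I_{\Gamma_0}$. So the terms of (5.2) for $Y_{\mathcal C}$ satisfy the bounds (5.1), with $c$ the length of $\Gamma_0$.

Let $\Gamma\supset\Gamma_0$ be finite. For large $e$, the terms with $\alpha\in\Lambda_\Gamma$ add up to
$$\delta(\Gamma,\mathcal C)=\frac{\#\{y\in\mathcal O_\Gamma^n:F(y)=0,\ y|_{\Gamma_0}\in\mathcal C\}}{(\#\mathcal O_\Gamma)^{n-R}}.$$
This number does not depend on $e$.

There are finitely many subschemes of $B$ of length at most $r$. If $\Gamma$ contains them all and $e$ is large, then $\Lambda_\Gamma$ contains every $\alpha$ of rank at most $r$, by Lemma 3.1. By (5.1), $|\mu_e(Y_{\mathcal C})-\delta(\Gamma,\mathcal C)|$ is then bounded by a quantity that tends to $0$ with $1/r$, independently of $\Gamma$ and $e$. Hence both limits below exist, and
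$$\lim_{e\to\infty}\mu_e(Y_{\mathcal C})=\lim_\Gamma\delta(\Gamma,\mathcal C).\tag{5.3}$$

*Existence of the local densities.* Let $\ell<\ell'$, and let $e$ be large. Suppose that $\alpha\in\Lambda_{x^{\ell'}}$ has rank at most $\ell$. Each component of $\alpha$ factors through $x^{\ell'}$ and through a scheme of length at most $\ell$. Restriction to their union is surjective, so it factors through their intersection. Thus $\alpha\in\Lambda_{x^\ell}$. The first bound in (5.1) now shows that the sequences defining $\omega_x$ and $\omega_x^*$ are Cauchy.

*Absolute convergence.* Take finitely many points $x$, an integer $\ell$, and $e$ large. The spaces $\Lambda_{x^\ell}$ meet pairwise only in $0$. The second bound in (5.1), with $J=S$, therefore gives
$$\sum_x|\omega_x-1|\le2q^{\gamma RAz_0}.$$
With $J=I_x$ it gives
$$0\le\omega_x-\omega_x^*\le2q^{-n\deg x+\gamma RA(\deg x+z_0)}\le2q^{\gamma RAz_0-2\gamma\deg x}.$$
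This is summable over $x$, because $\gamma>m$. So both products converge absolutely. Since $\delta$ is multiplicative over the points of $\Gamma$, the right side of (5.3) is the product of the local densities whenever $\mathcal C$ is a product of local conditions.

*Positivity.* Let $x$ be non-exceptional and $\alpha\in\Lambda_{x^\ell}$. The cone of Lemma 4.3 is again supported on $x^\ell$. So, for $e$ large, we may use Lemma 4.4 in place of Proposition 4.5, and the estimates for these $\alpha$ hold with $z_0=0$. This gives
$$|\omega_x-1|\le4q^{-\gamma},\qquad\omega_x-\omega_x^*\le2q^{-2\gamma}.$$
Hence $\omega_x^*>0$.

### 5.3. Base points of large degree

As in Poonen's closed point sieve [Poo], it remains to control points of large degree. For $D\ge0$, let $Y_D$ be the set of $y\in W_e$ that vanish at some closed point of degree greater than $\gamma D$.

**Lemma 5.2.** *If $e\ge e_0$ and $2e\ge\gamma D$, then $\mu_e(Y_D)\le4q^{\gamma RAz_0-\gamma(D+1)}$.*

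*Proof.* Let $y$ vanish at such a point $x$. The image of $S_{2e}$ in the fibre at $x$ has dimension at least $\min(\deg x,2e+1)>\gamma D$. By Proposition 3.2, some linear form $\beta$ on $S_{2e}$ factors through $x$ and has rank $r>D$.

Put $J=\operatorname{Ann}(\beta)$. Then $J\supset I_B$ and $y\in W_{e,J}$. This subspace has codimension $nr$ in $W_e$. By Lemma 3.1 we may take $c=2^Mr$. So (5.1) and (5.2) give
$$\mu_e(W_{e,J})\le2q^{-nr+\gamma RA(2^Mr+z_0)}\le2q^{\gamma RAz_0-2\gamma r}.$$
There are at most $q^{\gamma r}$ forms $\beta$ of rank $r$. Sum over $r>D$. ∎

*Proof of Theorem 5.1.* Let $\mathcal C$ be the condition that $y$ vanishes at no point of degree at most $\gamma D$. By (5.3),
$$\mu_e(Y_{\mathcal C})\longrightarrow\prod_{\deg x\le\gamma D}\omega_x^*\prod_{\deg x>\gamma D}\omega_x.$$
The set of nowhere vanishing $y$ is $Y_{\mathcal C}\setminus Y_D$. Apply Lemma 5.2, let $D\to\infty$, and divide by the number $q-1$ of scalars. This gives the formula for $N^*(e)$.

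Let $m\ge2$. If $y$ vanishes on a divisor, it vanishes at points of arbitrarily large degree, so it lies in every $Y_D$. The set of these $y$ therefore has measure $o(1)$. The formula for $N(e)$ follows from (5.3) with no local condition.

Finally, suppose that there is no exceptional point. We may take $z_0=0$ by Proposition 4.5. Then (5.1) with $c=r=0$, and Lemma 5.2 with $D=0$, give
$$\big|(q-1)\,q^{-\Delta(e)}N^*(e)-1\big|\le8q^{-\gamma}<1\qquad(e\ge e_0).$$
In particular $N^*(e)>0$. The threshold $e_0$ was determined over $\bar k$, so the same estimate holds over every finite extension of $k$.

The space of sections is open in a subscheme of $\mathbf P(W_e)$ defined by $\dim E_e$ equations. Each of its components thus has dimension at least $\Delta(e)-1$. By the Lang–Weil estimate, there is exactly one geometric component, and it has that dimension. ∎

### 5.4. The two cases of Theorem 1.1

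The number $\kappa$ in Theorem 5.1 is $O_B(R^2d^{2m})$.

In case 2, use the gauge of §2.2 and part 1 of Proposition 2.4. Since $n$ is at least the Birch rank, both hypotheses of Theorem 5.1 hold when $C$ is large.

In case 1, use the gauge of §2.3. Part 2 of Proposition 2.4 gives $n_0=O_B(R^3d^{2m+2})$ such that the systems in $n_0$ variables with $\kappa_m<\kappa$ form a proper closed set. This set is stable under scaling and under Galois conjugation. It is therefore contained in the zero locus of a non-zero homogeneous polynomial $\Theta$ over $\mathbf F_p$.

Choose $C$ so that $n\ge(m+1)n_0$ and $n\geq2^M\gamma AR+2\gamma$. Let $\Phi^{(1)},\dots,\Phi^{(m+1)}$ be the restrictions of a system $\Phi$ to $m+1$ disjoint groups of $n_0$ variables. Define
$$\mathcal Y=\{\Phi:\ \Theta(\Phi^{(1)})=\dots=\Theta(\Phi^{(m+1)})=0\}.$$
These equations involve disjoint sets of coefficients, so $\mathcal Y$ has codimension $m+1$. Outside $\mathcal Y$ we have $\kappa_m\ge\kappa$, and Theorem 5.1 applies.

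It remains to estimate the proportion of admissible $F$. Choose the coefficients of $F$ uniformly in $V_a$. The sections $\theta_i=\Theta(F^{(i)})$ are independent. Let $1\le i\le m$, and suppose that $\theta_1,\dots,\theta_{i-1}$ cut out a scheme of pure dimension $m-i+1$. By Bézout's theorem it has $O(a^{i-1})$ irreducible components.

Each component has positive dimension, so the image of $V_a$ in its function field, after a trivialisation of $\mathcal O(a)$, has at least $q^{a+1}$ elements. By the Schwartz–Zippel lemma, $\theta_i$ vanishes on a given component with probability at most $q^{-a-1}\deg\Theta$. Hence, with probability $1-O(a^{m-1}q^{-a})$, the sections $\theta_1,\dots,\theta_m$ have only finitely many common zeros. This completes the proofs of Theorem 1.1 and Corollary 1.2. ∎

**Question 5.3.** Does case 2 of Theorem 1.1 hold over every finite field, with a bound polynomial in $d$? The gauge of §2.3 does not suffice. For example, it vanishes on the Fermat form whenever $d\geq p$.
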